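\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\setlist[enumerate,1]{label=(\arabic*),leftmargin=2.8em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Cs}{\ensuremath{\mathrm{C}^*}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\JS}{\mathcal Z}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Tor}{Tor}

\title[Cantor Spectra and Nonconjugate Diagonals]
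{Cantor Spectra and Nonconjugate Diagonals in Classifiable $\mathrm{C}^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every classifiable \Cs-algebra has continuum many pairwise nonconjugate \Cs-diagonals with one and the same spectrum. This spectrum can be chosen totally disconnected if and only if the algebra has real rank zero. In particular, every unital UCT Kirchberg algebra, and every unital stably finite classifiable algebra of real rank zero, arises from continuum many nonisomorphic minimal amenable \'etale equivalence relations on the Cantor set. There is no restriction on torsion in $K$-theory, and no twist is needed. For the AD algebra recently studied by Cui, we also obtain continuum many nonconjugate diagonals whose spectrum is the dense amalgam of circles.
\end{abstract}

\maketitle

\section{Introduction}

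By the work of Kumjian \cite{K} and Renault \cite{R2}, choosing a Cartan subalgebra in a separable \Cs-algebra amounts to presenting the algebra by a twisted, topologically principal, \'etale groupoid. The \Cs-diagonals correspond to the principal groupoids. Two Cartan subalgebras are called conjugate if an automorphism of the algebra maps one onto the other. Conjugate subalgebras have homeomorphic spectra, and we study how badly the converse fails.

We call a nonzero \Cs-algebra \emph{classifiable} if it is simple, separable, nuclear, absorbs the Jiang--Su algebra $\JS$, and satisfies the UCT. Every such algebra has a \Cs-diagonal. The stably finite case is due to Li \cite{L1}, and the purely infinite case was completed by Evington and Sibbel \cite[Theorem~B]{ES3} and, independently, by Oyetunbi and Yang \cite{OY}. Li and Renault obtained nonconjugate Cartan subalgebras in many classifiable algebras by varying the dimension of the spectrum or the isotropy groups \cite{LR}.

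Nonconjugate diagonals with a \emph{fixed} spectrum have been found in more restricted settings. Blackadar's construction gives uncountably many in the CAR algebra \cite{B}; see also \cite{KW}. Li found continuum many with Menger curve spectrum in each unital stably finite classifiable algebra whose $K_0$-group is torsion-free and whose $K_1$-group vanishes \cite[Theorem~1.4]{L2}. Recently, Cui \cite[Theorem~4]{Cui} treated an example with torsion, namely the unital monotracial classifiable AD algebra $\mathcal A$ with
\[
 (K_0(\mathcal A),[1],K_1(\mathcal A))\cong(\Z[1/3],1,\Z/2\Z).
\]
This algebra has real rank zero. Cui constructed in it a sequence of nonconjugate diagonals whose common spectrum is the dense amalgam of circles $\widetilde\sqcup(S^1)$ of \cite{S}, a one-dimensional space.

For zero-dimensional spectra, even existence has been known only for special classes. Putnam constructed \'etale equivalence relations on the Cantor set with any noncyclic simple dimension group as $K_0$ and any countable torsion-free abelian group as $K_1$ \cite{P1}. Ala, Liao and Tikuisis realized certain torsion in the zeroth homology \cite{ALT}. Cantor spectrum diagonals exist in $\mathcal O_2$ \cite{SW}, in $\mathcal O_k$ for finite $k$ \cite{ES1}, and in further families of Kirchberg algebras \cite{BCSS,ES1}. As for nonuniqueness, Kopsacheilis and Winter found countably many nonconjugate Cantor spectrum diagonals in the CAR algebra \cite{KW}.

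Our first result settles both the existence and the number of such diagonals. We write $\mathfrak c=2^{\aleph_0}$. A separable algebra has at most $\mathfrak c$ closed subsets, so the cardinality in each theorem below is the largest possible.

\begin{maintheorem}[See Theorem~\ref{thm:cantor}]\label{main1}
For a classifiable \Cs-algebra $A$, the following are equivalent:
\begin{enumerate}
\item $A$ has real rank zero;
\item $A$ has a \Cs-diagonal with totally disconnected spectrum;
\item $A$ has $\mathfrak c$ pairwise nonconjugate \Cs-diagonals with trivial twist, whose spectrum is the Cantor set if $A$ is unital, and the product of the Cantor set with $\N$ otherwise.
\end{enumerate}
\end{maintheorem}

This applies to $\mathcal A$, to the CAR algebra, and to all UCT Kirchberg algebras, including $\mathcal O_\infty$. If the spectrum is not required to be zero-dimensional, the real rank plays no role.

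\begin{maintheorem}[See Theorem~\ref{thm:general}]\label{main2}
Let $A$ be a nonzero separable $\JS$-stable \Cs-algebra with a Cartan subalgebra $B$. Then $A$ has $\mathfrak c$ pairwise nonconjugate Cartan subalgebras with a common spectrum, and these are \Cs-diagonals if $B$ is. In particular, every classifiable \Cs-algebra has $\mathfrak c$ mutually isomorphic, pairwise nonconjugate \Cs-diagonals.
\end{maintheorem}

In the algebra $\mathcal A$ one can also keep the spectrum used by Cui.

\begin{maintheorem}[See Theorem~\ref{thm:amalgam}]\label{main3}
There are $\mathfrak c$ pairwise nonconjugate \Cs-diagonals in $\mathcal A$ with spectrum $\widetilde\sqcup(S^1)$.
\end{maintheorem}

To prove Theorem~\ref{main1}, we start from an equivalence relation whose homology is a free group concentrated in degree zero. We then add arrows along closed sets which meet each orbit at most once. Joining two points imposes one relation on $H_0$, while larger sets carry $H_1$ and a conjugacy invariant. Enlarging an AF relation along a thin set is an idea from the absorption theorem \cite{GMPS} and from \cite{P1,ALT}, and Lemma~\ref{lem:glue} is an elementary homological counterpart of Putnam's excision theorem \cite{P2}. Our purely infinite starting relation comes from the liberation technique of \cite{SW,ES2}. The counting argument is of the type used by Ozawa in \cite{O}. Theorems~\ref{main2} and~\ref{main3} use point evaluations in the manner of Goodearl \cite{G} and Dadarlat \cite{D}. The former also uses the tensor product method of \cite{LR}, and the latter modifies Cui's construction and uses Cui's invariant.

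Section~\ref{sec:pre} collects background and introduces the conjugacy invariant. Section~\ref{sec:attach} develops the attaching procedure. Theorem~\ref{main1} is proved in Section~\ref{sec:cantor}, and the other two theorems in Section~\ref{sec:limits}.

\section{Preliminaries}\label{sec:pre}

We put $\N=\{1,2,\dots\}$, write $\overline\N=\N\cup\{\infty\}$ for its one-point compactification, and denote the $2$-adic integers by $\Z_2$.

\begin{definition}
A \emph{relation} on a compact metrizable space $X$ is a second countable, locally compact, Hausdorff, principal \'etale groupoid $G$ with unit space $X$. It is \emph{ample} if $X$ is totally disconnected. We view $G$ as a subset of $X\times X$ with its own topology, write $\Delta$ for the diagonal, and identify a bisection with the partial map it induces. The set of invariant probability measures is $M(G)$.
\end{definition}

For a relation $G$, the subalgebra $C(X)\subseteq C_r^*(G)$ is a \Cs-diagonal with Weyl groupoid $G$, and restriction identifies the tracial states with $M(G)$ \cite{K,R2}. The algebra is simple if $G$ is minimal. It is nuclear if and only if $G$ is amenable \cite{AR}, and it then satisfies the UCT \cite{Tu}. In particular, amenability passes to products and to increasing unions of open subrelations. By \cite{R3}, $G$ is amenable if and only if there are Borel families of probability measures $m_n^x$, with $m_n^x$ supported on the orbit of $x$, such that
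\begin{equation}\label{eq:borel}
 \lim_n\|m_n^x-m_n^y\|_1=0\qquad\text{for all }(x,y)\in G.
\end{equation}

For a unital algebra $A$, let $\rho_A\colon K_0(A)\to\Aff T(A)$ be the pairing with traces. We set $\Aff\varnothing=0$.

\begin{theorem}\label{thm:class}
Unital classifiable \Cs-algebras are determined up to isomorphism by $(K_0(A),[1],K_1(A),T(A),\rho_A)$. Such an algebra has real rank zero if and only if $\rho_A$ has dense range. Nonzero projections in its stabilization are equivalent whenever their $K_0$-classes agree.
\end{theorem}

The first assertion is the classification theorem \cite{Ph,GLN,EGLN,TWW,CETWW}, in the form given in \cite{CGSTW}. The others follow from \cite{Ro} in the finite case and are standard in the purely infinite case.

For an ample relation $G$, let $G^{[n]}$ be the space of tuples $(x_0,\dots,x_n)$ in a single orbit, topologized as the space of strings of $n$ composable arrows. The homology $H_*(G)$ is that of the complex $C_c(G^{[n]},\Z)$, whose differential is the alternating sum of the push-forwards along the face maps \cite{CM,M1}. We write $[U]\in H_0(G)$ for the class of a clopen set. For an open subrelation $G_0\subseteq G$, the homology of the quotient complex is $H_*(G,G_0)$. We need the following facts.

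\begin{enumerate}[label=(H\arabic*)]
\item Homology commutes with increasing unions of open subrelations, and is unchanged by restriction to a clopen set meeting every orbit. For an AF relation, $H_0$ is the dimension group and $H_k=0$ for $k\geq1$ \cite{M1}.
\item A closed invariant set $Y$ gives a short exact sequence of complexes, and hence an exact sequence
\[
 \cdots\to H_k(G|_{X\setminus Y})\to H_k(G)\to H_k(G|_Y)\to H_{k-1}(G|_{X\setminus Y})\to\cdots.
\]
\item The group $H_k(G\times G')$ is an extension of $\bigoplus_{i+j=k-1}\Tor(H_i(G),H_j(G'))$ by $\bigoplus_{i+j=k}H_i(G)\otimes H_j(G')$ \cite[Theorem~2.4]{M2}.
\item If $G$ is amenable and $H_k(G)=0$ for $k\geq2$, then the canonical map $H_0(G)\to K_0(C_r^*(G))$ is an isomorphism, and $H_1(G)\cong K_1(C_r^*(G))$. Indeed, the spectral sequence $H_p(G,K_q(\mathbb C))\Rightarrow K_{p+q}(C_r^*(G))$ of \cite[Theorem~A]{PY} applies by \cite{Tu}, and it collapses.
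\item Let $O\subseteq X$ be open and let $\sigma\colon O\to X$ be a local homeomorphism without periodic points. Its Deaconu--Renault groupoid is an amenable relation \cite{R1}. The groups $H_0$ and $H_1$ are the cokernel and kernel of $1-\sigma_*\colon C_c(O,\Z)\to C(X,\Z)$, and the higher groups vanish.
\end{enumerate}
For (H5), note that the edges $\{y,\sigma y\}$ make each orbit a tree. The chain complexes of these trees form a two-term resolution of the constant $G$-sheaf $\Z$. Both terms are induced from the unit space, so their homology is concentrated in degree zero, where it equals $C_c(O,\Z)$ and $C(X,\Z)$, respectively.

We use the following form of the groupoid model for inductive limits.

\begin{lemma}[{\cite[Section~3]{BL2}, \cite[Section~5]{L1}}]\label{lem:limit}
Let $G_n$ be relations on $X_n$, and let $p_n\colon X_{n+1}\to X_n$ be continuous surjections. Suppose that $G_n$ acts continuously on $X_{n+1}$ along $p_n$, and that $G_n\ltimes X_{n+1}$ is an open subrelation of $G_{n+1}$. Then each $G_n$ acts on $X=\varprojlim X_n$, the union $G=\bigcup_nG_n\ltimes X$ is a relation, and $C_r^*(G)=\varinjlim C_r^*(G_n)$. The connecting maps are given by pulling back and extending by zero.
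\end{lemma}

Finally, we define the invariant which will separate conjugacy classes.

\begin{definition}
For a bisection $V$ of an \'etale groupoid, let $\Per(V)\subseteq\N$ be the set of least periods of the periodic points of its partial map. For a Cartan subalgebra $B\subseteq A$, let $\mathfrak P(B)$ be the family of all sets $\Per(V)$, where $V$ is an open bisection of the Weyl groupoid which contains a compact set $K$ with $\Per(K)=\Per(V)$.
\end{definition}

In particular, $\Per(V)\in\mathfrak P(B)$ if $V$ is compact and open. If a relation acts on a space along a surjection, then the lift of a bisection to the action groupoid has the same periods, because a relation has no isotropy.

\begin{lemma}\label{lem:count}
Let $(B_S)$ be a family of Cartan subalgebras of a separable \Cs-algebra. If $\bigcup_S\mathfrak P(B_S)$ has cardinality $\mathfrak c$, then the family meets $\mathfrak c$ conjugacy classes.
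\end{lemma}

\begin{proof}
Since $\mathfrak P(B)$ is a conjugacy invariant, it suffices to show that it is countable. Fix a countable base of the Weyl groupoid. Given $K\subseteq V$ as in the definition, there is a finite union $W$ of basic sets with $K\subseteq W\subseteq V$. As $\Per$ is monotone, $\Per(V)=\Per(W)$.
\end{proof}

\section{Attaching blocks to \'etale equivalence relations}\label{sec:attach}

\subsection{Gluing along a closed set}

\begin{lemma}\label{lem:glue}
Let $G$ and $E$ be ample relations on $X$. Let $Y$ be a closed $E$-invariant set meeting each $G$-orbit at most once, and let $[Y]_G$ be its $G$-saturation. Suppose that the open subrelation $E^\circ=\Delta\cup E|_{X\setminus Y}$ of $E$ is also an open subrelation of $G$. Then the equivalence relation $G'$ generated by $G$ and $E$ has an \'etale topology in which both are open subrelations, and:
\begin{enumerate}
\item $[Y]_G$ is $G'$-invariant, and $G'$ equals $G$ on its complement;
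\item $G'$ is amenable if $G$ and $E$ are;
\item inclusion induces an isomorphism $H_*(E,E^\circ)\cong H_*(G',G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the groupoid of germs generated by the open bisections of $G$ and $E$. It is \'etale and second countable, and contains $G$ and $E$ as open subgroupoids. A germ of $E$ outside $Y$ lies in $G$, and a germ of $G$ with source and range in $Y$ is a unit. Hence every germ not in $G$ has the form $g'eg$, with $g,g'\in G$ and $e\in E|_Y\setminus\Delta$. Such a germ joins two different $G$-orbits. Thus the groupoid is principal. It is Hausdorff because it injects continuously into $X\times X$. This gives $G'$ and proves (1).

Let $p\colon[Y]_G\to Y$ be the Borel map sending $x$ to the point of $Y$ in its $G$-orbit. For $x\in[Y]_G$, use the measures \eqref{eq:borel} of $E$ at $p(x)$. For other $x$, use those of $G$. This proves (2).

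The two relative complexes are $C_c(\Omega_n,\Z)$ and $C_c(\Omega_n^E,\Z)$, where
\[
 \Omega_n=(G')^{[n]}\setminus G^{[n]},\qquad
 \Omega_n^E=E^{[n]}\setminus(E^\circ)^{[n]}=\Omega_n\cap E^{[n]}.
\]
In the differentials, faces lying in a single $G$-orbit are discarded. Let $(x_0,\dots,x_n)\in\Omega_n$ and $y=p(x_0)$. Choose open bisections $e_j$ of $E$ and $g_j$ of $G$ with $e_jy=p(x_j)$ and $g_jp(x_j)=x_j$. For a small neighbourhood $O$ of $y$, the map
\[
 z\longmapsto(g_0e_0z,\dots,g_ne_nz)
\]
is a homeomorphism of $O$ onto an open subset of $(G')^{[n]}$. After shrinking $O$, any two of the $e_j$ agree either everywhere or nowhere on $O$. The displayed tuple then lies in $\Omega_n$ exactly when $z\in Y$, and in that case $p(g_je_jz)=e_jz$. So $O\cap Y$ is a chart for $\Omega_n$. The maps
\[
 p_\#(x_0,\dots,x_n)=(px_0,\dots,px_n),\qquad
 h_i(x_0,\dots,x_n)=(x_0,\dots,x_i,px_i,\dots,px_n)
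\]
carry this chart to charts of the same form. They are therefore local homeomorphisms $\Omega_n\to\Omega_n^E$ and $\Omega_n\to\Omega_{n+1}$.

If a face lies in one $G$-orbit, so do its images under $p_\#$ and the $h_i$. Consequently $(p_\#)_*$ is a chain map, and the usual prism identity $\partial h+h\partial=(p_\#)_*-\mathrm{id}$ holds in the relative complex for $h=\sum_i(-1)^i(h_i)_*$. Since $p_\#$ is the identity on $\Omega_n^E$, this proves (3).
\end{proof}

\subsection{Initial relations and blocks}

\begin{definition}
A \emph{datum} $(\Gamma,u,T,\rho)$ consists of a countable abelian group $\Gamma$, an element $u\in\Gamma$, a metrizable Choquet simplex $T$, possibly empty, and a homomorphism $\rho\colon\Gamma\to\Aff T$ with dense range and $\rho(u)=1$. An ample relation $G$ on $X$ \emph{realizes} the datum if $(H_0(G),[X],M(G))\cong(\Gamma,u,T)$ in such a way that integration corresponds to $\rho$. We write $a\ll b$ if $\rho(a)<\rho(b)$ at every point of $T$. This always holds when $T=\varnothing$.
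\end{definition}

We call a relation on the Cantor set $X$ \emph{contracting} if every nonempty open set contains the range of a compact open bisection with source $X$. A contracting relation is minimal and has no invariant probability measure.

\begin{lemma}\label{lem:base}
Every datum with $\Gamma$ free of infinite rank is realized by a minimal amenable relation $R$ on the Cantor set, with $H_k(R)=0$ for $k\geq1$, such that:
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item if $U\neq\varnothing$ is clopen and $0\ll a\ll[U]$, then $a=[V]$ for a clopen set $\varnothing\neq V\subsetneq U$;
\item two nonempty clopen sets with the same class are the source and range of a compact open bisection.
\end{enumerate}
Moreover, $R$ is AF if $T\neq\varnothing$, and contracting if $T=\varnothing$.
\end{lemma}

\begin{proof}
If $T\neq\varnothing$, the cone $\{0\}\cup\{a:a\gg0\}$ makes $\Gamma$ a noncyclic simple dimension group with state space $T$ \cite{EHS}. Let $R$ be tail equivalence on a Bratteli diagram for $(\Gamma,u)$. Properties (C1) and (C2) follow by counting paths at a sufficiently late level.

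Suppose that $T=\varnothing$. Let $\Sigma$ be the compact space of all finite and infinite words over $\N$, whose clopen sets are generated by the cylinders $\Sigma_w$ of words with prefix $w$. The functions $1_{\Sigma_w}$, for $w$ finite, form a basis of $C(\Sigma,\Z)$. On $X=\Sigma\times\Z_2$, let $\sigma$ delete the first letter of a nonempty word and add $1$ to the second coordinate. It has no periodic points; let $R$ be its relation. The map $\sigma_*$ lowers the length of cylinders by one. Hence $1-\sigma_*$ is injective with cokernel $C(\Z_2,\Z)\cong\Gamma$, and (H5) gives the homology.

A nonempty open set contains some $\Sigma_w\times(c+2^k\Z_2)$. For $1\leq j\leq2^k$, choose a word $v_j$ beginning with $wj$ such that $j-|v_j|\equiv c\pmod{2^k}$. On $\Sigma\times(j+2^k\Z_2)$ use the map $(x,\omega)\mapsto(v_jx,\omega-|v_j|)$. These maps have disjoint ranges in the given set, so $R$ is contracting.

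The nonempty clopen sets, modulo compact open bisections, thus form a commutative semigroup under disjoint union in which every equation $a+x=b$ is solvable. Such a semigroup is a group. Sending a clopen set to its class in this group, and $\varnothing$ to $0$, is additive and invariant. It therefore induces an inverse of the natural map from this group to $H_0(R)$. This proves (C1) and (C2). Finally, restrict $R$ to a nonempty clopen set of class $u$.
\end{proof}

\begin{definition}
A \emph{block} is an amenable ample relation $E$ on a space $Z=Y\sqcup\bigsqcup_{n\in\N}F_n$ such that:
\begin{enumerate}
\item each $F_n$ is a finite orbit of isolated points, and $\bigcup_nF_n$ is dense;
\item $H_k(E)=0$ for $k\geq2$;
\item the counting map $H_0(E)\to\Z^{\N}$, $[f]\mapsto\bigl(\sum_{z\in F_n}f(z)\bigr)_n$, is injective.
\end{enumerate}
We put $Z_n=Z\setminus(F_1\cup\dots\cup F_n)$, $E^\circ=\Delta\cup E|_{Z\setminus Y}$, and $L(E)=\ker(H_0(E^\circ)\to H_0(E))$.
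\end{definition}

The relation $E^\circ$ is AF. By (H2), $H_0(E^\circ)$ is an extension of the free group $C(Y,\Z)$ by $\bigoplus_n\Z$, so it is free. Countable subgroups of $\Z^\N$ are free by Specker's theorem \cite{Sp}, so $H_0(E)$ is free too. We may therefore fix a splitting into countable free groups
\begin{equation}\label{eq:split}
 H_0(E^\circ)=H_0(E)\oplus L(E).
\end{equation}
The simplest block is the compact relation $E_*$ on $\overline\N\times\{0,1\}$ which identifies $(n,0)$ with $(n,1)$ for all $n\in\overline\N$. It has $H_1(E_*)=0$ and $L(E_*)\cong\Z$.

In the next two lemmas, $E$ is a block and $R$ is a relation on $X$ as in Lemma~\ref{lem:base}. A homomorphism $\kappa$ from $H_0(E)$ or $H_0(E^\circ)$ to $H_0(R)$ is called \emph{thin} if
\[
 0\ll\kappa[U]\ll[X]\ \text{ for all nonempty clopen }U\subseteq Z,
 \qquad \|\rho(\kappa[Z_n])\|\longrightarrow0.
\]

\begin{lemma}\label{lem:thin}
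There is a thin homomorphism $\lambda\colon H_0(E)\to H_0(R)$.
\end{lemma}

\begin{proof}
If $T=\varnothing$, take $\lambda=0$. Otherwise put $\varepsilon_n=2^{-n-2}/|F_n|$, regard $H_0(E)$ as a subgroup of $\Z^\N$, and choose a basis $b_1,b_2,\dots$ of it. Every $a\in H_0(E)$ satisfies $a(n)=O(|F_n|)$. So a sequence $w_n\in\Aff T$ with $\varepsilon_n/2\leq w_n\leq3\varepsilon_n/2$ defines a homomorphism $\Phi_w(a)=\sum_na(n)w_n$. For nonempty clopen $U$ we have $0<\Phi_w[U]<1$, and $\|\Phi_w[Z_n]\|\to0$. By freeness, it suffices to find $w$ with $\Phi_w(b_k)\in\rho(\Gamma)$ for all $k$.

Start with $w_n=\varepsilon_n$. At step $k$, linear independence gives a finitely supported rational sequence $c$ with $\sum_nc_nb_j(n)=\delta_{jk}$ for $j\leq k$. By density, choose $\eta\in\Aff T$ such that $\Phi_w(b_k)+\eta\in\rho(\Gamma)$ and $\|c_n\eta\|\leq2^{-k-1}\varepsilon_n$ for all $n$. Replace $w_n$ by $w_n+c_n\eta$. This corrects the value at $b_k$ and does not change the earlier values. The sequences converge within the required bounds, and by dominated convergence the limit has the desired property.
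\end{proof}

\begin{lemma}\label{lem:embed}
Let $\kappa\colon H_0(E^\circ)\to H_0(R)$ be thin and let $N\subseteq X$ be meagre. There are a clopen set $W\subseteq X$ and a continuous action of $E$ on $W$ along a surjection $\pi\colon W\to Z$ such that:
\begin{enumerate}
\item $[\pi^{-1}(U)]=\kappa[U]$ for every clopen $U\subseteq Z$;
\item $\pi$ is injective on $\pi^{-1}(Y)$, and this set misses $N$ and meets each $R$-orbit at most once;
\item $E^\circ\ltimes W$ is an open subgroupoid of $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $N$ by closed nowhere dense sets $N_k$, and write $R$ as an increasing union of compact sets $K_k$. By (C1), choose a nonempty clopen set $W=W_Z$ of class $\kappa[Z]$. We construct successively finer clopen partitions $\{P\}$ of $Z$ and matching partitions $\{W_P\}$ of $W$ into nonempty clopen sets, with $[W_P]=\kappa[P]$. By (C1), every refinement of the first partition can be matched by a refinement of the second.

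At step $k$, first refine so that each $P$ has diameter less than $1/k$. For the cells $P$ meeting $Y$, choose points $x_P\in W_P\setminus N_k$ in pairwise different orbits. This is possible because orbits are countable. Since $K_k\setminus\Delta$ is compact, these points have clopen neighbourhoods $O_P\subseteq W_P\setminus N_k$ of diameter less than $1/k$ whose union $O_k$ satisfies $K_k\cap(O_k\times O_k)\subseteq\Delta$. By minimality, $[O_P]\gg0$. Hence, for large $n$, each of these cells satisfies $P\not\subseteq Z_n$ and $\kappa[P\cap Z_n]\ll[O_P]$. Split $P$ into $P\cap Z_n$ and $P\setminus Z_n$, and use (C1) to place $W_{P\cap Z_n}$ inside $O_P$.

These partitions define a continuous surjection $\pi$ with $\pi^{-1}(P)=W_P$ for all cells, and (1) follows. At step $k$, each fibre over $Y$ was placed inside one $O_P$. Thus such a fibre is a singleton, and $\pi^{-1}(Y)\subseteq\bigcap_kO_k$. This proves (2).

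The clopen sets $\pi^{-1}(z)$, for $z\in F_n$, all have the same class. By (C2), identify them with one of their number by bisections of $R$. This defines the action over $F_n$ and gives (3). Over $Y$, the action is determined by (2). It is continuous over the isolated points. If $(e_j,x_j)\to(e,x)$ with $\pi(x)\in Y$, then every cluster point of $e_jx_j$ lies in $\pi^{-1}(r(e))=\{ex\}$. So the action is continuous over $Y$ as well.
\end{proof}

\subsection{Realization of a datum}

\begin{proposition}\label{prop:realize}
Let $(\Gamma,u,T,\rho)$ be a datum and let $E_1,\dots,E_m$ be blocks, where $m\geq0$. There is a minimal amenable relation $G$ on the Cantor set which realizes the datum and has the following properties:
\begin{enumerate}
\item $H_1(G)\cong\bigoplus_{i\leq m}H_1(E_i)$, and $H_k(G)=0$ for $k\geq2$;
\item for each compact open bisection of some $E_i$, there is a compact open bisection of $G$ with the same periods;
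\item $C_r^*(G)$ is classifiable.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Construction.} Put $E_i=E_*$ for $i>m$. Choose a surjection $q\colon\widetilde\Gamma\to\Gamma$ from a countable free abelian group, with kernel of infinite rank, and an isomorphism
\[
 \iota\colon\bigoplus_{i\in\N}L(E_i)\longrightarrow\ker q.
\]
Lift $u$ to $\widetilde u$, and let $R$ be a relation on $X$ given by Lemma~\ref{lem:base} for $(\widetilde\Gamma,\widetilde u,T,\rho q)$. Take thin maps $\lambda_i$ from Lemma~\ref{lem:thin}. Using \eqref{eq:split}, define $\kappa_i$ to be $\lambda_i$ on $H_0(E_i)$ and $\iota$ on $L(E_i)$. It is thin because $\rho q\iota=0$.

Apply Lemma~\ref{lem:embed} successively to the $\kappa_i$. We obtain maps $\pi_i$ on clopen sets $W_i$. Let $Y_i\subseteq W_i$ be the closed set in part (2) of that lemma. At step $i$ we take $N=\bigcup_{j<i}[Y_j]_R$. This set is meagre, since a closed set meeting each orbit of the minimal relation $R$ at most once has empty interior. Put $G_0=R$. Inductively, $G_{i-1}$ equals $R$ outside the invariant set $N$, so $Y_i$ meets each $G_{i-1}$-orbit at most once. Lemma~\ref{lem:glue}, applied to $G_{i-1}$, $\Delta\cup(E_i\ltimes W_i)$ and $Y_i$, gives an amenable relation $G_i$. Let $G=\bigcup_iG_i$. It is amenable and minimal, and lifting bisections gives (2).

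\emph{Homology.} Pulling back along $E_i\ltimes W_i\to E_i$ is a chain map. It is an isomorphism on the complexes relative to $E_i^\circ$ and $E_i^\circ\ltimes W_i$, because $\pi_i$ restricts to a homeomorphism on $Y_i$. With Lemma~\ref{lem:glue}, we obtain a map from the long exact sequence of $(E_i,E_i^\circ)$ to that of $(G_i,G_{i-1})$ which is an isomorphism on the relative groups. Since $E_i^\circ$ is AF, the groups $H_k(G_i,G_{i-1})$ vanish for $k\neq1$, and
\[
 0\to H_1(E_i)\to H_1(G_i,G_{i-1})\to L(E_i)\to0
\]
is exact. By Lemma~\ref{lem:embed}(1), the boundary map to $H_0(G_{i-1})$ is induced by $\iota|_{L(E_i)}$. Assume inductively that
\[
 H_0(G_{i-1})=\widetilde\Gamma\big/\iota\bigl(\textstyle\bigoplus_{j<i}L(E_j)\bigr).
\]
Then $L(E_i)$ injects into this group. Hence the same formula holds for $G_i$, and $0\to H_1(G_{i-1})\to H_1(G_i)\to H_1(E_i)\to0$ is exact. The pull-back map splits this sequence. The higher homology does not change. By (H1), we get $H_0(G)=\Gamma$ and (1).

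\emph{Measures.} Each $Y_i$ meets every infinite $R$-orbit at most once, so it is null for every $\mu\in M(R)$. The relation $G$ equals $R$ outside the invariant null set $\bigcup_i[Y_i]_R$. Therefore $M(G)=M(R)$, and $G$ realizes the datum.

\emph{Classifiability.} Only $\JS$-stability of $A=C_r^*(G)$ remains. Let $a\in A$ be positive and nonzero. Choose a point $x$ at which its conditional expectation has a value $t>0$. By principality, $1_Ua1_U$ is close to $t1_U$ for a small clopen neighbourhood $U$ of $x$. Hence $1_U\precsim a$. If $T=\varnothing$, then $1\precsim1_U$ because $R$ is contracting. So $A$ is a Kirchberg algebra, and is $\JS$-stable.

Let $T\neq\varnothing$. By \cite[Theorem~4.1]{HO}, it suffices to find, for each $n$ and $a$, completely positive contractive order zero maps $\phi\colon M_n\to A$ which are approximately central and satisfy $1-\phi(1)\precsim a$. Fix $l\in\N$ and finitely many compact open bisections $V$ of $G$. Choose a compact open symmetric set $K\subseteq G$ containing them and $\Delta$. Put $\delta=\min_{\mu\in M(G)}\mu(U)>0$.

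The compact set $N_0=s(K\setminus R)$ lies in $\bigcup_i[Y_i]_R$. Thus the compact set $K^lN_0\subseteq X$ is null for all $\mu\in M(G)$. By Dini's theorem, there is a clopen $N_1\supseteq N_0$ with $\mu(K^lN_1)<\delta/2$ for all $\mu$. Set
\[
 h=1-\frac1l\sum_{j=0}^{l-1}1_{K^jN_1}.
\]
Then $\|[h,1_V]\|\leq1/l$. Since $h$ vanishes on $N_1$, each $1_Vh$ is a locally constant function with compact support in $R$. So $h$ and all $1_Vh$ belong to one finite-dimensional stage $A_0$ of the AF algebra $C_r^*(R)$. The multiplicities of $A_0$ in later stages tend to infinity. Hence there is a $*$-homomorphism $\psi\colon M_n\to A_0'\cap C_r^*(R)$ with $1-\psi(1)=1_{N_2}$, where $N_2$ is clopen and $\mu(N_2)<\delta/2$ for all $\mu$. The map $\phi=h\psi$ has order zero, and
\[
 \|[1_V,\phi(b)]\|=\|\psi(b)[1_V,h]\|\leq\|b\|/l\qquad(b\in M_n).
\]
Finally, $1-\phi(1)\leq1_{K^lN_1\cup N_2}\precsim1_U\precsim a$, by (C1) and (C2).
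\end{proof}

\section{Existence and nonuniqueness of Cantor spectrum diagonals}\label{sec:cantor}

\subsection{Blocks with prescribed first homology}

Proposition~\ref{prop:realize} with $m=0$ already produces arbitrary torsion in $H_0$. We use products to move such groups to degree one, and then turn the products into blocks.

\begin{definition}
Let $Q$ be an ample relation on $Y$. A \emph{finite approximation} of $Q$ consists of finite sets $F_n\subseteq Y$ converging to $Y$ in the Hausdorff metric, and a relation $\widehat Q$ on
\[
 (Y\times\{\infty\})\cup\bigcup_n(F_n\times\{n\})\subseteq Y\times\overline\N
\]
which has each $F_n\times\{n\}$ as an orbit and restricts to the topological groupoid $Q$ at level $\infty$.
\end{definition}

If two relations have finite approximations, so does their product: restrict the product of the approximations to the closed invariant set on which the two levels agree.

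\begin{lemma}\label{lem:approx}
If $T\neq\varnothing$ and $m=0$, then the relation $G$ constructed in Proposition~\ref{prop:realize} has a finite approximation.
\end{lemma}

\begin{proof}
Only copies of $E_*$ were attached. Thus $G$ is generated by $R$ and homeomorphisms $\gamma_i\colon U_i\to V_i$, where $U_i$ and $V_i$ are disjoint clopen sets. The germs of $\gamma_i$ lie in $R$ except at one point $y_i$, and all the points $y_i,\gamma_iy_i$ lie in different $R$-orbits. Write $R=\bigcup_lR_l$, where $R_l$ is given by the clopen towers at level $l$ of the Bratteli diagram.

Fix $n$. For $i\leq n$, choose a clopen neighbourhood $U_{i,n}\subseteq U_i$ of $y_i$ such that both $U_{i,n}$ and $V_{i,n}=\gamma_iU_{i,n}$ have diameter less than $1/n$. Take $l\geq n$ so large that the floors of the towers of $R_l$ have diameter less than $1/n$, that these sets are unions of floors, and that $R_l$ contains the compact bisections $\gamma_i|_{U_i\setminus U_{i,n}}$. Let $F_n$ consist of $m_v\geq1$ classes of $R_l$ from each tower $v$. The conditions
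\[
 |F_n\cap U_{i,n}|=|F_n\cap V_{i,n}|\qquad(i\leq n)
\]
are homogeneous linear equations in the $m_v$ with integer coefficients. For $\mu\in M(G)$, the measures of the tower bases form a strictly positive real solution. Hence there is a solution in positive integers, which we use. The set $F_n$ is $1/n$-dense and $R_n$-invariant.

Let $\widehat R_l$ be the compact relation which is the full relation on $F_n\times\{n\}$ for $n<l$, and is given by $R_l$ at the levels $l\leq n\leq\infty$. Then $\widehat R=\bigcup_l\widehat R_l$ is a finite approximation of $R$. For $x\in U_i$ and $i\leq n\leq\infty$, put $\widehat\gamma_i(x,n)=(\gamma_ix,n)$, except that on $F_n\cap U_{i,n}$ we replace $\gamma_i$ by any bijection onto $F_n\cap V_{i,n}$. At level $n$, this is a bijection $F_n\cap U_i\to F_n\cap V_i$ within distance $1/n$ of $\gamma_i$. So $\widehat\gamma_i$ is a homeomorphism between disjoint clopen sets. Since $U_{i,n}$ shrinks to $y_i$, its germs lie in $\widehat R$ except at $(y_i,\infty)$. Adjoin the $\widehat\gamma_i$ to $\widehat R$ one at a time by Lemma~\ref{lem:glue}, using the closed sets $\{y_i,\gamma_iy_i\}\times\{\infty\}$. The union is a finite approximation of $G$.
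\end{proof}

\begin{lemma}\label{lem:block}
Let $Q$ be an amenable ample relation with $H_k(Q)=0$ for $k\geq2$, and suppose that every $\mu\in M(Q)$ is injective as a map $H_0(Q)\to\mathbb R$. Then any finite approximation $\widehat Q$ is a block, and $H_1(\widehat Q)\cong H_1(Q)$.
\end{lemma}

\begin{proof}
Amenability follows from \eqref{eq:borel}. By (H2), $H_k(\widehat Q)=0$ for $k\geq2$, and
\[
 0\to H_1(\widehat Q)\to H_1(Q)\to\textstyle\bigoplus_n\Z\to H_0(\widehat Q)\to H_0(Q)\to0
\]
is exact. The composite of $\bigoplus_n\Z\to H_0(\widehat Q)$ with the counting map is the inclusion into $\Z^\N$. Hence $H_1(\widehat Q)\cong H_1(Q)$. Suppose that $[f]$ is in the kernel of the counting map. A cluster point of the normalized counting measures of the orbits $F_n\times\{n\}$ is a measure $\mu\in M(Q)$ with $\mu(f|_Y)=0$. So $[f|_Y]=0$. Thus $[f]$ comes from $\bigoplus_n\Z$, and it vanishes.
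\end{proof}

\begin{proposition}\label{prop:h1}
Every countable abelian group $\Lambda$ is isomorphic to $H_1(E_1)\oplus H_1(E_2)$ for some blocks $E_1,E_2$.
\end{proposition}

\begin{proof}
Let $\mathcal S$ be the relation of the odometer $x\mapsto x+1$ on the profinite completion of $\Z$. It is uniquely ergodic, with $H_0=\Q$, $H_1=\Z$ and no higher homology. It has a finite approximation: take $F_n=\{0,\dots,n!-1\}$, and the germs of the powers of the homeomorphism which adds $1$ modulo $n!$ at level $n$.

For a datum in which $T$ is a point, write $G(\Gamma)$ for the relation of Proposition~\ref{prop:realize} with $m=0$. It is uniquely ergodic, its homology is $\Gamma$ concentrated in degree zero, and it has a finite approximation by Lemma~\ref{lem:approx}. On a product of two uniquely ergodic relations, the product measure is the only invariant probability measure. Let $\Lambda_0$ be the torsion subgroup of $\Lambda$.

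Suppose first that $\Lambda/\Lambda_0$ is neither $0$ nor $\Z$. Embed it in $\mathbb R$ so that the image contains $1$. The image is noncyclic and hence dense, so we obtain a datum with group $\Lambda$. By (H3), the relation $Q=G(\Lambda)\times\mathcal S$ has
\[
 H_0(Q)=\Lambda\otimes\Q,\qquad H_1(Q)=\Lambda,\qquad H_k(Q)=0\quad(k\geq2).
\]
Its invariant measure is injective on $\Lambda\otimes\Q=(\Lambda/\Lambda_0)\otimes\Q$. By Lemma~\ref{lem:block}, we can take $E_1=\widehat Q$ and $E_2=E_*$.

Otherwise $\Lambda$ is $\Lambda_0$ or $\Lambda_0\oplus\Z$. Put $Q=G(\Q\oplus\Lambda_0)\times G(\Q\oplus\Q/\Z)$, where in both data $u=(1,0)$ and $\rho$ is the first projection. The tensor product of a torsion group with a divisible group is zero. So (H3) gives
\[
 H_0(Q)=\Q,\qquad H_1(Q)=\Tor(\Lambda_0,\Q/\Z)\cong\Lambda_0,\qquad H_k(Q)=0\quad(k\geq2).
\]
Lemma~\ref{lem:block} applies to $Q$ and to $\mathcal S$. Take $E_1=\widehat Q$, and let $E_2$ be $E_*$ or $\widehat{\mathcal S}$, respectively.
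\end{proof}

\subsection{Blocks with prescribed periods}

\begin{lemma}\label{lem:marker}
For every infinite set $S\subseteq\{2,4,8,\dots\}$, there are a block $E_S$ with $H_1(E_S)=0$ and a compact open bisection $V$ of $E_S$ with $\Per(V)=S$.
\end{lemma}

\begin{proof}
For $\ell\in S$, consider the segment
\[
 I_\ell=\{(j,\ell-1-j,j):0\leq j<\ell\}\subseteq\{0,1,\dots,\infty\}^2\times\Z_2.
\]
Let $Z$ be the closure of the union of the segments. The points of the segments are isolated in $Z$. The remaining points are $(j,\infty,j)$ and $(\infty,j,-1-j)$ for $0\leq j<\infty$, and $(\infty,\infty,\omega)$ for $\omega\in\Z_2$. The formula $\sigma(a,b,\omega)=(a+1,b-1,\omega+1)$ defines a homeomorphism of $\{b>0\}$ onto $\{a>0\}$ without periodic points. Let $E_S$ be its relation. The segments are orbits, and they have dense union. An element of $\ker(1-\sigma_*)$ vanishes at the first point of each segment, and hence everywhere. By (H5), $H_k(E_S)=0$ for $k\geq1$.

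Let $f\in C(Z,\Z)$ have sum zero over each segment. For some power of two $N$, it depends only on
\begin{equation}\label{eq:triple}
 (\min(a,N),\ \min(b,N),\ \omega\bmod N).
\end{equation}
On the region $a,b\geq N$ it is $N$-periodic; let $c$ be its sum over one period. For $\ell\geq2N$, the sum over $I_\ell$ is $c_0+(\ell/N-2)c$, with $c_0$ independent of $\ell$. Since $S$ is infinite, $c=0$. Let $g(z)$ be the sum of $f$ along the segment of $z$, up to and including $z$. On segments of length at least $2N$, this depends only on \eqref{eq:triple}. For $b\geq N$ this is because $c=0$, and for $b<N$ it is because $g(z)$ is minus the sum over the last $b$ points. So $g$ extends continuously to $Z$. It vanishes on $\{b=0\}$, and $f=g-\sigma_*g$. Hence the counting map is injective, and $E_S$ is a block.

Let $V$ be given by $\sigma^2$, $\sigma$, $\sigma^{-2}$, $\sigma^{-1}$ on the clopen sets
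\[
 \{\omega\text{ even},\,b\geq2\},\qquad\{b=1\},\qquad\{\omega\text{ odd},\,a\geq2\},\qquad\{a=1\},
\]
respectively. On $I_\ell$ it is the single cycle $(0,2,\dots,\ell-2,\ell-1,\dots,3,1)$. It runs through each of the two half-lines as one infinite orbit, and acts by $\pm2$ on the two parity classes of the copy of $\Z_2$. Thus $\Per(V)=S$.
\end{proof}

\subsection{The real rank zero theorem}

\begin{theorem}\label{thm:cantor}
For a classifiable \Cs-algebra $A$, the three conditions of Theorem~\ref{main1} are equivalent.
\end{theorem}

\begin{proof}
$(1)\Rightarrow(3)$. Suppose first that $A$ is unital. By Theorem~\ref{thm:class}, $(K_0(A),[1],T(A),\rho_A)$ is a datum. Choose $E_1,E_2$ by Proposition~\ref{prop:h1} for $\Lambda=K_1(A)$. For $S$ as in Lemma~\ref{lem:marker}, apply Proposition~\ref{prop:realize} to $E_1,E_2,E_S$, and call the resulting relation $G_S$. By (H4) and Theorem~\ref{thm:class}, $C_r^*(G_S)\cong A$. This gives a diagonal $B_S\subseteq A$ with Cantor spectrum, trivial twist, and $S\in\mathfrak P(B_S)$. Lemma~\ref{lem:count} proves (3).

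If $A$ is nonunital, real rank zero gives orthogonal nonzero projections $q_1,q_2,\dots$ whose partial sums form an approximate unit. The corner $q_1Aq_1$ is unital, classifiable and of real rank zero. Write it as $C_r^*(G_S)$, with unit space $X$. Then $A\otimes\mathcal K\cong C_r^*(G_S\times\N^2)$, where $\N^2$ is the full equivalence relation on $\N$, and $q_1$ is equivalent to the projection of $U_1=X\times\{1\}$. Each $[q_j]$ lifts to an element $a\gg0$ in the homology of the initial relation $R$. By Lemma~\ref{lem:base}, such an element is the class of a nonempty compact open set $U_j\subseteq X\times\N$. We may take the $U_j$ disjoint. By Theorem~\ref{thm:class}, $q_j$ is equivalent to $1_{U_j}$. Summing the partial isometries identifies $A$ with the algebra of the restriction of $G_S\times\N^2$ to $\bigsqcup_jU_j$. This space is a countably infinite disjoint union of open Cantor sets, and the restriction contains $G_S$ as an open subgroupoid. So Lemma~\ref{lem:count} applies again.

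$(3)\Rightarrow(2)$ is trivial.

$(2)\Rightarrow(1)$. Real rank zero is invariant under stable isomorphism. After cutting by a projection of the diagonal, we may thus assume that $A$ is unital, with diagonal $C(X)$. We may also assume that $T(A)\neq\varnothing$. The Weyl groupoid is a minimal ample relation, and its orbits are infinite because $A$ is infinite-dimensional. Tracial states factor through the expectation onto a diagonal \cite{K}. So the real span of the functions $\rho_A[1_U]$, for $U$ clopen, separates the points of $T(A)$. It contains the constants, and is therefore dense in $\Aff T(A)$.

Fix a nonempty clopen set $U$, a number $t\in[0,1]$, and $\varepsilon>0$. Since orbits are infinite, there is a nonempty clopen $O\subseteq U$ with $\mu(O)<\varepsilon$ for all invariant probability measures $\mu$. By minimality and compactness, $U\setminus O$ has a finite clopen partition whose members are mapped into $O$ by bisections. After refining, this partitions $U$ into clopen towers whose bases partition $O$. Select $\lfloor tk\rfloor$ floors from each tower of height $k$, and let $V$ be their union. Then $|\mu(V)-t\mu(U)|\leq\mu(O)<\varepsilon$ for all $\mu$. Hence the closure of $\rho_A(K_0(A))$ contains the real span above, and Theorem~\ref{thm:class} gives (1).
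\end{proof}

\section{Nonuniqueness through inductive limits}\label{sec:limits}

\subsection{The Jiang--Su algebra and \texorpdfstring{$\JS$}{Z}-stable algebras}

Continuum many nonconjugate diagonals of $\JS$ with a common spectrum are known from \cite{L2}. We need a family which is distinguished by $\mathfrak P$, because membership in $\mathfrak P$ survives tensor products. For $S\subseteq\N$, put
\[
 S^\sharp=\{4^k:k\in S\}\cup\{4^k/2:k\in\N\setminus S\}.
\]
The set $S^\sharp$ determines $S$.

\begin{proposition}\label{prop:js}
There are \Cs-diagonals $D_S\subseteq\JS$, for $S\subseteq\N$, which all have the same spectrum and satisfy $S^\sharp\in\mathfrak P(D_S)$.
\end{proposition}

\begin{proof}
Put $F_k=\{0,\dots,4^k-1\}\times\{k\}$ and $Z=(\Z_2\times\{\infty\})\cup\bigcup_kF_k\subseteq\Z_2\times\overline\N$. Define a homeomorphism $v_S$ of $Z$ as follows. At level $\infty$ it adds $1$. On $F_k$ it adds $1$ cyclically if $k\in S$, and cyclically within each half of $F_k$ if $k\notin S$. Then $\Per(v_S)=S^\sharp$. Let $Q_S$ be the groupoid of germs generated by $v_S$ and the permutations of the individual sets $F_k$. It is a relation, and it is amenable by \eqref{eq:borel}.

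Let $C=([0,1]\times Z)/(\{0\}\times Z)$ be the cone, with apex $*$. Let $\mathcal C_S$ be the relation on $C$ which is the union of the open subgroupoids $\Delta$ and $(0,1]\times Q_S$. Its \Cs-algebra is the unitization of $C_0((0,1])\otimes C_r^*(Q_S)$. By \cite{DPS}, there is a minimal amenable relation $\mathcal R$ on a compact space $\Xi$ with $C_r^*(\mathcal R)\cong\JS$. The space $\Xi$ is infinite and connected, and $M(\mathcal R)$ has a single element $\mu$. For $n\geq0$, set
\[
 X_n=C\times\Xi^n,\qquad G_n=\mathcal C_S\times\mathcal R^n.
\]

The following choices are made independently of $S$. Take a sequence $k(n)$ in which every positive integer occurs infinitely often. For each $n$, choose a nonempty open set $O\subseteq\Xi$ and open bisections $\theta_z$ of $\mathcal R$ with source $O$, indexed by $z\in F_{k(n)}$, such that $O$ and the sets $\theta_zO$ are pairwise disjoint. In particular, $\mu(O)\leq1/2$. Choose a continuous surjection $h\colon\Xi\to[0,1]$ with support in $O$. Define a continuous surjection $q_n\colon C\times\Xi\to C$ by
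\[
 q_n([t,z'],\xi)=[th(\xi),z'],\qquad q_n(c,\theta_z\xi)=[h(\xi),z]\qquad(\xi\in O),
\]
and by $q_n=*$ elsewhere. Put $p_n(c,\eta,\xi)=(q_n(c,\xi),\eta)$ for $\eta\in\Xi^n$. The space $X=\varprojlim(X_n,p_n)$ does not depend on $S$.

For $t>0$, let the arrow of $\mathcal C_S$ from $[t,z]$ to $[t,z']$ act on $q_n^{-1}([t,z])$ by
\[
 ([t',z],\xi)\mapsto([t',z'],\xi),\qquad(c,\theta_z\xi)\mapsto(c,\theta_{z'}\xi).
\]
The action groupoid is the union of $\Delta$, the set $((0,1]\times Q_S)\times\{h>0\}$, and the products of $C$ with the restrictions of $\theta_{z'}\theta_z^{-1}$ to $\theta_z\{h>0\}$. It is therefore an open subrelation of $\mathcal C_S\times\mathcal R$. Letting $\mathcal R^n$ act on $\eta$, we can apply Lemma~\ref{lem:limit}. We obtain an amenable relation $G$ on $X$, and we claim that $C_r^*(G)\cong\JS$.

For $n\geq1$, the algebra $C_r^*(G_n)$ is $\JS$-stable and has $(K_0,[1],K_1)\cong(\Z,1,0)$. Both properties pass to the limit; see \cite{TW} for the first. The invariant probability measures on $X_n$ have the form $\nu\times\mu^n$. For $\xi\notin O$, the point $q_n(c,\xi)$ does not depend on $c$. Hence $(p_n)_*$ contracts norm distances between invariant probability measures by the factor $\mu(O)\leq1/2$. So $C_r^*(G)$ has exactly one tracial state.

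To prove minimality, let $U\subseteq X_n$ be nonempty and open. It contains a point with cone coordinate $[t,z]$, where $t>0$ and $z\in F_k$ for some $k$. Each function $h$ attains the value $1$. So for every $m\geq n$, the preimage of $U$ in $X_m$ contains a point $([t,z],\eta)$. Choose $m$ with $k(m)=k$, and $\xi$ with $h(\xi)=t$ at that stage. The preimage of $U$ in $X_{m+1}$ contains $C\times\{(\eta,\theta_z\xi)\}$. By compactness, it contains $C\times U'$ for some nonempty open $U'\subseteq\Xi^{m+1}$, and so it meets every $G_{m+1}$-orbit. Hence $G$ is minimal, and Theorem~\ref{thm:class} proves the claim.

Let $D_S$ be the image of $C(X)$ in $\JS$. The open bisection $(0,1]\times v_S$ of $G_0$ and its compact subset $\{1\}\times v_S$ both have period set $S^\sharp$. Their lifts to $G_0\ltimes X\subseteq G$ show that $S^\sharp\in\mathfrak P(D_S)$.
\end{proof}

\begin{theorem}\label{thm:general}
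Let $B$ be a Cartan subalgebra of a nonzero separable $\JS$-stable \Cs-algebra $A$. The subalgebras $B\otimes D_S$ of $A\otimes\JS\cong A$ are mutually isomorphic Cartan subalgebras, and they represent $\mathfrak c$ conjugacy classes. They are \Cs-diagonals if $B$ is.
\end{theorem}

\begin{proof}
A tensor product of Cartan pairs is a Cartan pair, and its Weyl groupoid is the product of the Weyl groupoids \cite[Lemma~5.1]{BL1}. In particular, a product of diagonals is a diagonal. Let $K\subseteq V$ witness $S^\sharp\in\mathfrak P(D_S)$, and choose $x\in\operatorname{Spec}(B)$. Then $\{x\}\times K\subseteq\operatorname{Spec}(B)\times V$ witnesses $S^\sharp\in\mathfrak P(B\otimes D_S)$. Now apply Lemma~\ref{lem:count}.
\end{proof}

Since every classifiable algebra has a diagonal \cite{L1,ES3}, this proves Theorem~\ref{main2}.

\begin{remark}
For a classifiable algebra which does not have real rank zero, Theorem~\ref{thm:cantor} shows that every diagonal has spectrum of positive dimension. We do not determine the least possible dimension in that case.
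\end{remark}

\subsection{The dense amalgam of circles}

For a diagonal $B$ and a circle component of its spectrum, consider the supremum of the numbers of points in which orbits of the Weyl groupoid meet that circle. Following \cite{Cui}, let $\mathfrak M(B)$ be the set of these suprema. It is a conjugacy invariant, and \cite{Cui} realizes the values $\{2,2r\}$.

We also need \cite[Theorem~0.2]{S}. It says that a compact metric space is homeomorphic to $\widetilde\sqcup(S^1)$ if it contains a countably infinite family of disjoint circles with the following properties: their diameters tend to zero; each has empty interior; their union is dense; and two distinct points not on a common member are separated by a clopen set which contains or misses each member.

\begin{theorem}\label{thm:amalgam}
For every $S\subseteq\N$ with $1\in S$, there is a \Cs-diagonal $B\subseteq\mathcal A$ with spectrum $\widetilde\sqcup(S^1)$ and $\mathfrak M(B)=\{2r:r\in S\}$.
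\end{theorem}

\begin{proof}
Let $\mathcal I$ be the relation on $\T$ which is the union of the open bisections $\Delta$ and $\{(z,\bar z):z\neq\pm1\}$. Its algebra is
\[
 \widetilde{\mathbb I}_2=\{f\in C([0,1],M_2):f(0),f(1)\in\mathbb C1\},
\]
for which $(K_0,[1],K_1)\cong(\Z,1,\Z/2\Z)$. Let $W\to\T$ be a covering of degree $d$, not necessarily connected. The pull-back of $\mathcal I$ to $W$ has as its algebra the compact operators on $C(W)\otimes_{C(\T)}\widetilde{\mathbb I}_2$. This is $M_d(\widetilde{\mathbb I}_2)$, because complex vector bundles over $\T$ are trivial.

Enumerate $S$ as $(r_n)_{n\geq0}$, allowing repetitions, and let $(z_n)$ be dense in $\T\setminus\{\pm1\}$. Choose $k_n\geq r_n$ such that $1+2k_n$ is a power of $3$. Let $W_n\to\T$ consist of one circle of degree $r_n$ and $k_n-r_n$ circles of degree one. Starting from $X_0=\T$, define coverings $c_n\colon X_n\to\T$ by
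\[
 F_n=c_n^{-1}\{z_n,\bar z_n\},\qquad X_{n+1}=X_n\sqcup(F_n\times W_n),
\]
where $c_{n+1}$ is $c_n$ on $X_n$ and the covering map on each copy of $W_n$. The degrees satisfy $d_{n+1}=(1+2k_n)d_n$. Let $G_n$ be the pull-back of $\mathcal I$ along $c_n$, so that $F_n$ is a $G_n$-orbit. Let $p_n\colon X_{n+1}\to X_n$ be the identity on $X_n$ and the first projection on $F_n\times W_n$. The relation $G_n$ acts on $X_n$ and on the first coordinate of $F_n\times W_n$, and the action groupoid is open in $G_{n+1}$. Lemma~\ref{lem:limit} gives a relation $G$ on $X=\varprojlim X_n$.

Each connecting map is the sum of the inclusion of a full corner and a homomorphism which factors through $M_{2d_n}$. It is thus an isomorphism on $K_1$, and it is unital. So $C_r^*(G)$ has $(K_0,[1],K_1)\cong(\Z[1/3],1,\Z/2\Z)$. A nonempty open subset of $X_n$ meets $F_m$ for some $m\geq n$. Its preimage in $X_{m+1}$ then contains a whole circle, which meets every orbit. Hence $G$ is minimal. Every measure in $M(G_{n+1})$ gives mass $d_n/d_{n+1}\leq1/3$ to $X_n$ and mass $k_n/d_{n+1}$ to each copy of $W_n$. So $(p_n)_*$ contracts distances by a factor of at most $1/3$, and the trace is unique. The limit is simple, infinite-dimensional and of nuclear dimension at most one, so it is $\JS$-stable \cite{W}. By Theorem~\ref{thm:class}, $C_r^*(G)\cong\mathcal A$. Let $B$ be the image of $C(X)$.

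Since the $p_n$ are retractions, $\bigcup_nX_n$ embeds densely in $X$. We check that its circles have the remaining properties listed above. A circle added at stage $n+1$ is collapsed to a point in $X_n$, so the diameters tend to zero. Each circle has empty interior: for every $n$ it meets $\bigcup_{m\geq n}F_m$ in a dense set, and for $f\in F_m$ the new circles in $\{f\}\times W_m$ have the same image in $X_m$ as $f$.

Let $x\neq y$ in $X$. If some coordinates $x_n,y_n$ lie on different circles of $X_n$, then the preimage of one of those circles is a separating clopen set of the required kind. Otherwise choose $n$ with $x_n\neq y_n$. The common circle of $x_{n+1}$ and $y_{n+1}$ is not collapsed by $p_n$, so $x_{n+1}=x_n$ and $y_{n+1}=y_n$. By induction, $x$ and $y$ lie on one circle of $X_n\subseteq X$. Thus $X\cong\widetilde\sqcup(S^1)$, and these circles are exactly its nontrivial components.

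Finally, $G_m|_{X_n}=G_n$ for $m\geq n$. So two points of $X_n\subseteq X$ are $G$-equivalent if and only if they are $G_n$-equivalent. An orbit therefore meets a circle of degree $r$ in at most $2r$ points, with equality over $\T\setminus\{\pm1\}$. The degrees which occur are exactly the elements of $S$.
\end{proof}

There are $\mathfrak c$ choices of $S$, so Theorem~\ref{main3} follows.

\end{document}
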